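\documentclass[11pt,reqno]{amsart}
\usepackage[vmargin=2cm,hmargin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\allowdisplaybreaks

\title{Asymptotics and inequalities for primes with even and odd digit sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}
\newtheorem*{ThmAgain}{Theorem 1}
\newtheorem{Con}{Conjecture}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\re}{Re}

\begin{document}
\begin{abstract}
Shevelev (2007) conjectured that the primes with odd binary digit sum stay ahead of those with even binary digit sum, and he predicted the size of their lead. We settle the corresponding problem in every even base $b\ge2^{16}$ for which $b+1$ is squarefree. The lead changes only finitely often, and the winner depends on the parity of the number of prime factors of $b+1.$ In base $2,$ where the conjecture itself remains open, we prove its analogue for squarefree numbers.
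\end{abstract}
\maketitle

\section{Introduction}\label{Intro}
Given an integer $b\ge2,$ every integer $n\ge0$ has a unique expansion $n=\sum_j n_jb^j$ with \textit{digits} $0\le n_j<b.$ Their sum is denoted by $s_b(n).$ For example, the primes below twenty are written in base $2$ as $10,$ $11,$ $101,$ $111,$ $1011,$ $1101,$ $10001$ and $10011,$ so five of them have an odd digit sum and three an even one. If $b$ is odd, then $s_b(n)$ has the parity of $n.$ We therefore assume throughout that $b$ is even.

Gelfond \cite{Gelfond} proved that the two parities are equally frequent in arithmetic progressions and among the squarefree numbers, and he asked about the primes. His question was answered by Mauduit and Rivat \cite{MR}. If $\pi_b(j,x)$ counts the primes $p\le x$ with $s_b(p)\equiv j\pmod2,$ their theorem gives
\[E_b(x):=\pi_b(0,x)-\pi_b(1,x)=O\big(x^{1-\delta}\big)\]
for some $\delta>0$ depending on $b.$

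Equidistribution leaves room for a bias. Newman \cite{Newman} showed that
\[U_3(x)=\sum_{0\le n<x,\ 3\mid n}(-1)^{s_2(n)}\]
is positive and of order $x^{\log3/\log4},$ and Coquet \cite{Coquet} found an exact formula for this sum. Other moduli and other bases are studied in \cite{DSk,DSt,SM}. As the primes avoid the multiples of $3,$ one may expect them to lean the other way. Shevelev \cite{Sh1,Sh2} made this precise.

\begin{Con}[Shevelev, 2007]\label{ConjS}~
\begin{enumerate}[{\rm (i)}]
\item For $x\ge7$ we have $\pi_2(0,x)\le\pi_2(1,x).$
\item The difference is eventually nonzero, and
\[\lim_{x\to\infty}\frac{\log(\pi_2(1,x)-\pi_2(0,x))}{\log x}=\frac{\log3}{\log4}.\]
\end{enumerate}
\end{Con}

This is very different from Chebyshev's race between the primes $4n+1$ and $4n+3,$ in which the lead changes infinitely often by a theorem of Littlewood \cite{Littlewood}. The conjectured lead is smaller than the number of primes by a power of $x,$ and as far as we know the eventual sign of $E_b(x)$ has not been determined in any even base. We do not prove Conjecture \ref{ConjS}, which concerns $b=2.$ Our purpose is to decide the race in large bases. Put
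\[\lambda=\lambda_b=\frac{1}{\log b}\log\cot\frac{\pi}{2(b+1)},\]
so that $\lambda_2=\log3/\log4,$ and let $E_b(x;a)$ be defined like $E_b(x),$ but counting only primes $p\equiv a\pmod{b+1}.$ We write $f\asymp g$ if $f/g$ lies between two \textit{positive} constants for all large values of the variable.

\begin{Thm}\label{Main}
Let $b\ge2^{16}$ be even.
\begin{enumerate}[{\rm (i)}]
\item If $b+1$ is squarefree, then $|E_b(x)|\asymp x^{\lambda}/\log x$ and, for all large $x,$
\[\begin{cases}
\pi_b(0,x)<\pi_b(1,x) & \text{if $b+1$ has an odd number of prime factors,}\\
\pi_b(0,x)>\pi_b(1,x) & \text{if $b+1$ has an even number of prime factors.}
\end{cases}\]
\item If $b+1$ is not squarefree, then $E_b(x)=O(x^{\lambda}(\log x)^{-C})$ for every $C>0.$
\item In both cases $-E_b(x;1)\asymp x^{\lambda}/\log x,$ whereas $E_b(x;-1)$ changes sign infinitely often.
\end{enumerate}
\end{Thm}

Thus, when $b+1$ is prime, as it is for $b=2,$ both parts of the conjecture carry over to base $b\ge2^{16}$ for large $x.$ The first such base is $2^{16}$ itself. The direction of the bias is not universal, however. Since $10^6+1=101\cdot9901,$ the primes with even digit sum win in base $10^6.$ Among the primes $p\equiv1\pmod{b+1},$ those with odd digit sum win in every even base $b\ge2^{16}.$

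In base $2$ we obtain the predicted sign and exponent with the squarefree numbers in place of the primes.

\begin{Thm}\label{Sqfree}
Let $\lambda=\log3/\log4.$ There is $c>0$ such that
\[\sum_{\substack{1\le n<x\\ n\ \mathrm{squarefree}}}(-1)^{s_2(n)}=-\frac{2}{\pi^2}U_3(x)+O\Big(x^{\lambda}e^{-c\sqrt{\log x}}\Big).\]
In particular, for large $x$ this sum is negative and of exact order $x^{\lambda}.$
\end{Thm}

Section \ref{Prelim} contains the estimates for the generating polynomial of $(-1)^{s_b(n)}$ and our application of the circle method. Both theorems are deduced in Section \ref{Proofs}.

\section{Preliminaries}\label{Prelim}
\subsection{Notation}
We write $e(\theta)=e^{2\pi i\theta},$ and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. The letter $p$ is reserved for primes, and $\mu$ and $\varphi$ are the functions of M\"obius and Euler. A star on a sum restricts it to reduced residue classes. All constants may depend on $b,$ and on $C$ where it occurs. We set
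\[t(n)=(-1)^{s_b(n)},\qquad\gamma=\frac{\pi}{b+1},\qquad A=\cot\frac{\gamma}{2}=b^{\lambda},\qquad\theta_0=\frac{b/2}{b+1}.\]
The fraction $\theta_0$ is in lowest terms, and $b\theta_0\equiv-\theta_0\pmod 1.$ Since $1/u-\cot u$ increases to $2/\pi$ on $(0,\pi/2],$ we have
\begin{equation}\label{Alower}
A>\frac{2b}{\pi}.
\end{equation}
The base is an arbitrary even number unless we say otherwise.

\subsection{A key identity}
For integers $N\ge0$ and $k\ge0$ let
\[T_N(\theta)=\sum_{0\le n<N}t(n)e(n\theta),\qquad P_k(\theta)=T_{b^k}(\theta),\qquad D(\theta)=\sum_{j=0}^{b-1}(-1)^je(j\theta).\]
If $0\le n<b^k,$ then $t(jb^k+n)=t(j)t(n).$ Hence
\begin{equation}\label{product}
T_{b^kM}(\theta)=P_k(\theta)T_M(b^k\theta)\qquad\text{and}\qquad P_k(\theta)=\prod_{j=0}^{k-1}D(b^j\theta).
\end{equation}
The expansion of $N$ splits $[0,N)$ into intervals $[jb^k,(j+1)b^k),$ fewer than $b$ for each $k.$ Therefore
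\begin{equation}\label{split}
|T_N(\theta)|\le b\sum_{b^k\le N}|P_k(\theta)|.
\end{equation}

\subsection{A reformulation of the problem}
For $(a,b+1)=1$ put
\[\vartheta(N;a)=\sum_{\substack{p<N\\ p\equiv a\ (\mathrm{mod}\ b+1)}}t(p)\log p,\qquad\vartheta(N)=\sum_{p<N}t(p)\log p.\]
Partial summation gives
\begin{equation}\label{partial}
E_b(x)=\frac{\vartheta(\lfloor x\rfloor+1)}{\log x}+\int_2^x\frac{\vartheta(\lfloor u\rfloor+1)}{u\log^2u}\,du,
\end{equation}
and likewise for $E_b(x;a).$ Once we know that $\vartheta(N)\ll N^{\lambda},$ the integral is $O(x^{\lambda}/\log^2x).$ It will thus suffice to evaluate $\vartheta(N;a)$ with an error $O(N^{\lambda}(\log N)^{-C}).$

\subsection{Gelfond's estimate}
The next lemma identifies the roots of unity at which $T_N$ grows fastest. The grouping of the factors into blocks of length one or two goes back to Gelfond's treatment \cite{Gelfond} of base $2.$

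\begin{Lem}\label{sup}
Uniformly in $\theta$ we have $T_N(\theta)\ll N^{\lambda}.$ Moreover, there is $c_0>0$ such that
\[T_N(h/q)\ll N^{\lambda-c_0/\log(2q)}\]
whenever $b^jh/q\not\equiv\pm\theta_0\pmod 1$ for all $j\ge0.$
\end{Lem}
\begin{proof}
We have $|D(\theta)|=\Delta(\|\theta-\frac12\|),$ where
\[\Delta(y)=\left|\frac{\sin\pi by}{\sin\pi y}\right|=\prod_{j=1}^{b-1}\left|2\sin\pi\Big(y+\frac jb\Big)\right|.\]
The function $\log\Delta$ is even and strictly concave on $(-1/b,1/b).$ So $H=-\Delta'/\Delta$ is nonnegative and strictly increasing on $[0,1/b).$ At $y_0=\frac12-\theta_0=\frac1{2(b+1)}$ we have $\Delta(y_0)=A<b.$ Furthermore,
\begin{equation}\label{far}
\Delta(y)\le\frac1{\sin(\pi/b)}<\frac{A^2}{b}<A\qquad\Big(\frac1b\le y\le\frac12\Big).
\end{equation}
The middle inequality is clear for $b=2.$ For $b\ge4$ it follows from $\sin(\pi/b)\ge2\sqrt2/b$ and \eqref{Alower}.

Write $y=\|\theta-\frac12\|$ and define
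\[g(\theta)=\begin{cases}
|D(\theta)|/A & \text{if }y\ge y_0,\\
|D(\theta)D(b\theta)|/A^2 & \text{if }y<y_0.
\end{cases}\]
Both expressions equal $1$ at $y=y_0,$ so $g$ is continuous. We claim that $g(\theta)<1$ if $y\ne y_0.$ For $y>y_0$ this follows from the monotonicity of $\Delta$ on $[0,1/b]$ and from \eqref{far}. For $y<y_0$ we have $|D(\theta)D(b\theta)|=\Delta(y)\Delta(z)$ with $z=\frac12-by>y_0.$ If $z\ge1/b,$ this is less than $A^2$ by \eqref{far}, since $\Delta(y)\le b.$ In the range $y_0<z<1/b$ the logarithmic derivative of the product with respect to $z$ is $H(y)/b-H(z)<0,$ and at $z=y_0$ the product equals $A^2.$ The claim follows.

Now divide the indices $0,\dots,k-1$ into blocks, from left to right. The block starting at $j$ is $\{j\}$ if $\|b^j\theta-\frac12\|\ge y_0,$ and $\{j,j+1\}$ otherwise. At most one index is left over. By \eqref{product},
\begin{equation}\label{blocks}
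|P_k(\theta)|\le bA^k\prod_{j\text{ starts a block}}g(b^j\theta)\le bA^k.
\end{equation}
Together with \eqref{split}, this proves the first assertion.

For the second, let $d(\theta)$ be the distance from $\theta$ to $\{\theta_0,-\theta_0\}$ in $\mathbb R/\mathbb Z.$ These two points are $2y_0$ apart and are interchanged by multiplication by $b.$ Hence $d(b\theta)\le b\,d(\theta),$ with equality if $d(\theta)\le y_0/b.$ For $\theta=h/q$ as in the statement, $d(b^j\theta)\ge2y_0/q$ for all $j.$ Let $\ell$ be the least positive integer with $b^{\ell}\ge q.$ Among any $\ell$ consecutive indices there is one with $d(b^j\theta)>y_0/b,$ because otherwise we would get $y_0\ge b^{\ell}\cdot2y_0/q.$

A block containing such an index starts at a point where $d\ge y_0/b^2.$ On the compact set of these points we have $g\le e^{-c_1}$ for some $c_1>0.$ There are at least $k/(2\ell)-1$ such blocks, and $\ell\ll\log(2q).$ So \eqref{blocks} gives $P_k(\theta)\ll b^{k(\lambda-c_0/\log(2q))}$ for some $0<c_0\le\lambda/3.$ We finish by summing the geometric series in \eqref{split}.
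\end{proof}

\subsection{A curve of von Koch type}
We next study $T_N$ at the dominant point $-\theta_0.$ In terms of the digits of $n,$
\[w(n):=t(n)e(-n\theta_0)=e^{i\gamma(n_0-n_1+n_2-\cdots)}.\]
Put
\[Z(M)=T_M(-\theta_0)=\sum_{0\le n<M}w(n),\qquad\omega=\frac{\pi}{2}-\gamma.\]
For $b=2$ the points $Z(M)$ trace the von Koch curve; see \cite{AS,Coquet}. We need the exact sector in which they lie.

\begin{Lem}\label{sector}
For every $M\ge1$ we have
\[M^{\lambda}\ll|Z(M)|\ll M^{\lambda}\qquad\text{and}\qquad0\le\Arg Z(M)\le\omega.\]
The argument of $Z(b^k)$ is $0$ for even $k$ and $\omega$ for odd $k.$
\end{Lem}
\begin{proof}
Let $\sigma_j=\sum_{0\le l<j}e^{i\gamma l},$ so that $\sigma_b=Ae^{i\omega}.$ Let $\mathcal T$ be the closed triangle with vertices $0,$ $1$ and $\frac12(1+i\cot\gamma).$ Its base angles equal $\omega.$ With a bar denoting complex conjugation, we claim that
\begin{equation}\label{triangles}
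\mathcal T_j:=\sigma_j+e^{i\gamma j}\mathcal T\subset\sigma_b\overline{\mathcal T}\qquad(0\le j<b).
\end{equation}

The $\sigma_j$ are consecutive vertices of a regular polygon $\mathcal P$ with $2(b+1)$ sides of length $1.$ Its center $O$ has distance $\frac12\cot\frac{\gamma}{2}$ from each side. The base of $\mathcal T_j$ is the side $[\sigma_j,\sigma_{j+1}].$ Its apex lies on the segment from the midpoint of this side to $O,$ at distance
\[\frac12\Big(\cot\frac{\gamma}{2}-\cot\gamma\Big)=\frac1{2\sin\gamma}\]
from $O.$ In particular $\mathcal T_j\subset\mathcal P.$

The triangle $\sigma_b\overline{\mathcal T}$ is an intersection of three half-planes. Two of them are bounded by the lines through the sides $[\sigma_0,\sigma_1]$ and $[\sigma_{b-1},\sigma_b],$ and they contain $\mathcal P.$ The third is bounded by the line through $\sigma_0$ and $\sigma_b,$ and it contains $\sigma_0,\dots,\sigma_b.$ This line has distance $\frac12$ from $O,$ and $O$ lies on its other side. Seen from $O,$ each apex makes an angle of at most $(b-1)\gamma/2=\omega$ with the perpendicular to the line. Its projection on this perpendicular is therefore at least $\cos\omega/(2\sin\gamma)=\frac12.$ So the apexes lie in the third half-plane too, which proves \eqref{triangles}.

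For even $k,$ $0\le j<b$ and $0\le M'\le b^k$ we have
\begin{equation}\label{recursion}
\frac{Z(jb^k+M')}{Z(b^k)}=\sigma_j+e^{i\gamma j}\frac{Z(M')}{Z(b^k)}.
\end{equation}
For odd $k$ the same holds with $\sigma_j$ and $e^{i\gamma j}$ conjugated. Thus $Z(b^k)$ equals $A^k$ for even $k$ and $A^ke^{i\omega}$ for odd $k.$ By \eqref{triangles} and induction on $k,$ the quotients $Z(M)/Z(b^k)$ with $0\le M\le b^k$ lie in $\mathcal T$ for even $k$ and in $\overline{\mathcal T}$ for odd $k.$ Taking $k$ large and even shows that $Z(M)$ lies in the stated sector.

Finally, let $b^k\le M<b^{k+1}.$ By \eqref{recursion}, the number $Z(M)/Z(b^k)$ or its conjugate lies in $\mathcal T_1\cup\dots\cup\mathcal T_{b-1}.$ This compact set does not contain $0,$ which is an extreme point of $\mathcal P$ and a vertex of none of these triangles. Hence $|Z(M)|/A^k$ is bounded above and below by positive constants.
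\end{proof}

\subsection{Circle method}
Let $L=\log N$ and
\[S(\theta)=\sum_{p<N}(\log p)\,e(-p\theta),\qquad V(\beta)=\sum_{0\le n<N}e(-n\beta).\]
For every real $\alpha,$ orthogonality gives
\begin{equation}\label{circle}
\sum_{p<N}t(p)e(p\alpha)\log p=\int_0^1T_N(\theta+\alpha)S(\theta)\,d\theta.
\end{equation}
We use two classical estimates, in both of which $(h,q)=1.$ The first is Vinogradov's bound in the form given in \cite[Theorem 3.1]{Vaughan}: if $q\le N$ and $|\theta-h/q|\le q^{-2},$ then
\begin{equation}\label{Vin}
S(\theta)\ll\big(Nq^{-1/2}+N^{4/5}+N^{1/2}q^{1/2}\big)L^4.
\end{equation}
The second is a consequence of the Siegel--Walfisz theorem \cite[Lemma 3.1]{Vaughan}: if $q$ and $N|\beta|$ are bounded by a fixed power of $L,$ then for some $c_2>0$
\begin{equation}\label{SW}
S\Big(\frac hq+\beta\Big)=\frac{\mu(q)}{\varphi(q)}V(\beta)+O\Big(Ne^{-c_2\sqrt L}\Big).
\end{equation}

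From these we shall deduce that, at the scale $N^{\lambda},$ the primes may be replaced by the integers coprime to $b(b+1).$

\begin{Lem}\label{transfer}
Let $b\ge2^{16}$ and $m=b(b+1),$ and suppose that $(b+1)\alpha\in\mathbb Z.$ For every $C>0,$
\[\sum_{p<N}t(p)e(p\alpha)\log p=\frac{m}{\varphi(m)}\sum_{\substack{0\le n<N\\(n,m)=1}}t(n)e(n\alpha)+O\big(N^{\lambda}L^{-C}\big).\]
\end{Lem}

The proof closes this section. Its plan, namely to combine \eqref{Vin} with mean values of a digital product in a large base, is that of Maynard \cite{Maynard}. Here every error has to be smaller than $N^{\lambda},$ so the mean values must involve the exact constant $A$ of Lemma \ref{sup}.

\subsection{Final lemmas}
Let $r=\frac43,$ and put
\[K=2\sum_{n\ge1\text{ odd}}n^{-r},\qquad\eta=\frac{\log K}{\log b}.\]
By convexity, $K\le2+2\cdot3^{-r}+\int_4^{\infty}u^{-r}du<4.36<2^{32/15}.$ Consequently
\begin{equation}\label{eta}
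\eta<\frac2{15}\qquad\text{if }b\ge2^{16}.
\end{equation}

\begin{Lem}\label{moment}
For all $k\ge0$ we have $\int_0^1|P_k(\theta)|^rd\theta\le(KA^r/b)^k.$
\end{Lem}
\begin{proof}
By \eqref{product},
\[\int_0^1|P_k(\theta)|^rd\theta=\frac1b\int_0^1F(\theta)|P_{k-1}(\theta)|^rd\theta,\qquad\text{where}\quad F(\theta)=\sum_{j=0}^{b-1}\Big|D\Big(\frac{\theta+j}{b}\Big)\Big|^r.\]
So it suffices to show that $F\le KA^r.$ Modulo $1,$ the numbers $(\theta+j)/b-\frac12$ are the numbers $(\pm n+s)/(2b),$ where $n=1,3,\dots,b-1$ and $s\in[-1,1]$ depends on $\theta.$ By continuity we may assume that $|s|<1.$ For $0<|u|\le\pi/2$ we have $(\sin u)^{-2}\le1+u^{-2},$ and so $|\sin u|^{-r}\le1+|u|^{-r}.$ Therefore
\begin{equation}\label{Fbound}
F(\theta)\le b+\Big(\frac{2b}{\pi}\Big)^r\sum_{n<b\text{ odd}}\cos^r\Big(\frac{\pi s}{2}\Big)\big((n+s)^{-r}+(n-s)^{-r}\big).
\end{equation}

We claim that the term of index $n$ is at most $2n^{-r}.$ Since $(1+v)^{-r}+(1-v)^{-r}$ increases with $|v|,$ it is enough to treat $n=1.$ Half of that term equals
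\[\left(\frac{\cos(\pi s/2)}{1-s^2}\right)^r\cdot\frac{(1+s)^r+(1-s)^r}{2}.\]
By the product formula for the cosine, the first factor is
\[\prod_{n\ge3\text{ odd}}\Big(1-\frac{s^2}{n^2}\Big)^r\le\exp\Big(-r\Big(\frac{\pi^2}{8}-1\Big)s^2\Big)\le e^{-0.3s^2}.\]
The second factor is a power series in $s^2$ with nonnegative coefficients, because $1<r<2.$ It is thus at most $1+(2^{r-1}-1)s^2\le e^{0.3s^2}.$ This proves the claim.

Lastly,
\[2\sum_{n>b\text{ odd}}n^{-r}\ge3(b+1)^{-1/3}\ge b\Big(\frac{\pi}{2b}\Big)^r.\]
Hence \eqref{Fbound} gives $F\le K(2b/\pi)^r,$ and this is less than $KA^r$ by \eqref{Alower}.
\end{proof}

For $R,B\ge1$ let $\mathfrak N(R,B)$ be the set of $\theta\in\mathbb R/\mathbb Z$ within distance $B/N$ of a fraction with denominator at most $R.$ The next lemma is an $L^r$ version of the hybrid estimate in \cite{Maynard}. For the large sieve applied to digital products, see also Fouvry and Mauduit \cite{FM}.

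\begin{Lem}\label{hybrid}
Let $b\ge2^{16}.$ Uniformly for $R,B\ge1$ and real $\alpha,$
\[\int_0^1|T_N(\theta)|^rd\theta\ll N^{r\lambda-1+\eta}\qquad\text{and}\qquad\int_{\mathfrak N(R,B)}|T_N(\theta+\alpha)|^rd\theta\ll N^{r\lambda-1}(R^2B)^{\eta}.\]
\end{Lem}
\begin{proof}
By \eqref{Alower} we have $r\lambda>1.$ The first bound follows from \eqref{split}, Minkowski's inequality and Lemma \ref{moment}. Let $u,v\ge0$ be the least integers with $b^u\ge R^2$ and $b^v\ge B,$ so that $K^{u+v}\ll(R^2B)^{\eta}.$ The second bound follows in the same way once we show that
\begin{equation}\label{hybridP}
\int_{\mathfrak N(R,B)}|P_k(\theta+\alpha)|^rd\theta\ll\Big(\frac{A^r}{b}\Big)^kK^{u+v}\qquad(b^k\le N).
\end{equation}

For $k\le u+v$ this is contained in Lemma \ref{moment}. Let $k>u+v.$ By \eqref{product} and \eqref{blocks},
\begin{equation}\label{three}
|P_k(\theta)|\ll|P_u(\theta)|\cdot A^{k-u-v}\cdot|P_v(b^{k-v}\theta)|.
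\end{equation}
The set $\mathfrak N(R,B)+\alpha$ is covered by the intervals $I$ of radius $b^{v-k}$ around the points $h/q+\alpha$ with $0\le h<q\le R$ and $(h,q)=1.$ Each $I$ consists of two periods of the last factor in \eqref{three}, so Lemma \ref{moment} gives
\begin{equation}\label{top}
\int_I|P_v(b^{k-v}\theta)|^rd\theta\le2b^{-k}(KA^r)^v.
\end{equation}

Let $J\supset I$ be the concentric interval of radius $b^{-u}.$ As in Gallagher's proof of the large sieve \cite{Gallagher},
\[\max_I|P_u|^r\le\frac{b^u}{2}\int_J|P_u|^r+r\int_J|P_u|^{r-1}|P_u'|.\]
The centers are at least $R^{-2}\ge b^{-u}$ apart modulo $1,$ so the intervals $J$ cover each point at most three times. Bernstein's inequality in $L^r$ \cite[Ch. X, \S3]{Zygmund} gives $\|P_u'\|_r\le2\pi b^u\|P_u\|_r.$ By H\"older's inequality and Lemma \ref{moment},
\begin{equation}\label{bottom}
\sum_I\max_I|P_u|^r\ll b^u\int_0^1|P_u|^r\le(KA^r)^u.
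\end{equation}
Now \eqref{hybridP} follows from \eqref{three}, \eqref{top} and \eqref{bottom}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
We may suppose that $N$ is large. Put $Q_0=L^{20(C+3)}.$ In \eqref{circle} we take $\mathfrak M=\mathfrak N(Q_0,Q_0^3)$ as the major arcs and its complement as the minor arcs.

\medskip
\noindent{\sc Step 1:} \textit{The minor arcs.} Let $\mathfrak K(Q)$ be the set of $\theta$ with $\|q\theta\|\le Q/N$ for some $1\le q\le Q.$ It increases with $Q,$ and $\mathfrak K(Q_0)\subset\mathfrak M.$ It is covered by the sets $\mathfrak N(R,2Q/R),$ where $R<2Q$ runs over the powers of $2.$ By Lemma \ref{hybrid},
\begin{equation}\label{TonK}
\int_{\mathfrak K(Q)}|T_N(\theta+\alpha)|^rd\theta\ll N^{r\lambda-1}Q^{2\eta}.
\end{equation}

Suppose that $1\le Q\le N^{2/5}$ and $\theta\notin\mathfrak K(Q).$ Dirichlet's theorem provides coprime $h,q$ with $q\le N/Q$ and $|q\theta-h|\le Q/N,$ and necessarily $q>Q.$ Then \eqref{Vin} gives $S(\theta)\ll NQ^{-1/2}L^4.$ Since $\int_0^1|S|^2\ll NL,$ we obtain
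\begin{equation}\label{fourth}
\int_{\theta\notin\mathfrak K(Q)}|S(\theta)|^4d\theta\ll N^3Q^{-1}L^9.
\end{equation}
We apply H\"older's inequality with exponents $\frac43$ and $4.$ By \eqref{TonK}, \eqref{fourth} and \eqref{eta},
\[\int_{\mathfrak K(2Q)\setminus\mathfrak K(Q)}|T_N(\theta+\alpha)S(\theta)|\,d\theta\ll N^{\lambda}Q^{\frac{3\eta}{2}-\frac14}L^3\le N^{\lambda}Q^{-\frac1{20}}L^3.\]
The sum of this over $Q=2^jQ_0\le N^{2/5}$ is $O(N^{\lambda}L^{-C}).$ What remains of the minor arcs lies outside $\mathfrak K(N^{2/5}).$ By \eqref{fourth} and the first bound in Lemma \ref{hybrid}, it contributes
\[\ll N^{\lambda+\frac{3\eta}{4}-\frac1{10}}L^3,\]
and the exponent of $N$ is smaller than $\lambda$ by \eqref{eta}.

\medskip
\noindent{\sc Step 2:} \textit{The major arcs.} These are disjoint and have total length $O(Q_0^5/N).$ As $T_N\ll N^{\lambda},$ the error in \eqref{SW} contributes $O(N^{\lambda}Q_0^5e^{-c_2\sqrt L}).$ We are left with
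\[\sum_{q\le Q_0}\frac{\mu(q)}{\varphi(q)}\sideset{}{^*}\sum_{h\bmod q}\int_{|\beta|\le Q_0^3/N}T_N\Big(\frac hq+\alpha+\beta\Big)V(\beta)\,d\beta.\]
We extend each integral to $|\beta|\le\frac12,$ which turns it into $T_N(h/q+\alpha).$ On the part of this range where $B/N\le|\beta|\le2B/N$ we have $V(\beta)\ll N/B$ and $h/q+\beta\in\mathfrak N(Q_0,2B).$ By H\"older's inequality, Lemma \ref{hybrid} and \eqref{eta}, the integral over this part is
\[\ll\frac NB\Big(\frac BN\Big)^{\frac14}N^{\lambda-\frac34}(Q_0^2B)^{\frac1{10}}=N^{\lambda}Q_0^{\frac15}B^{-\frac{13}{20}}.\]
Summing over $B=2^jQ_0^3,$ and then over $h$ and $q$ with the weights $1/\varphi(q),$ gives $O(N^{\lambda}Q_0^{-3/4}).$ Hence
\begin{equation}\label{series}
\sum_{p<N}t(p)e(p\alpha)\log p=\sum_{q\le Q_0}\frac{\mu(q)}{\varphi(q)}\sideset{}{^*}\sum_{h\bmod q}T_N\Big(\frac hq+\alpha\Big)+O\big(N^{\lambda}L^{-C}\big).
\end{equation}

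\medskip
\noindent{\sc Step 3:} \textit{The dominant fractions.} A squarefree $q$ that does not divide $m$ has a prime factor not dividing $m.$ This prime divides the reduced denominator of $b^j(h/q+\alpha)$ for every $j\ge0.$ So the second part of Lemma \ref{sup} applies to $h/q+\alpha,$ whose denominator is at most $(b+1)Q_0.$ These $q$ together contribute $O(N^{\lambda}Q_0e^{-c_3L/\log L})$ to \eqref{series}, for some $c_3>0.$ This is $O(N^{\lambda}L^{-C}).$ For the remaining $q,$ multiplicativity gives
\[\sum_{q\mid m}\frac{\mu(q)}{\varphi(q)}\sideset{}{^*}\sum_{h\bmod q}e\Big(\frac{hn}{q}\Big)=\begin{cases}
m/\varphi(m) & \text{if }(n,m)=1,\\
0 & \text{otherwise,}
\end{cases}\]
and the lemma follows.
\end{proof}

\section{Proof of the Main Theorems}\label{Proofs}
We can now combine Lemma \ref{transfer} with the sector found in Lemma \ref{sector}. Here is the statement to be proved.

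\begin{ThmAgain}
Let $b\ge2^{16}$ be even.
\begin{enumerate}[{\rm (i)}]
\item If $b+1$ is squarefree, then $\mu(b+1)E_b(x)\asymp x^{\lambda}/\log x.$
\item If $b+1$ is not squarefree, then $E_b(x)=O(x^{\lambda}(\log x)^{-C})$ for every $C>0.$
\item In both cases $-E_b(x;1)\asymp x^{\lambda}/\log x,$ whereas $E_b(x;-1)$ changes sign infinitely often.
\end{enumerate}
\end{ThmAgain}
\begin{proof}
Let $(a,b+1)=1,$ $m=b(b+1)$ and $M=\lfloor N/b\rfloor.$ Below, $\alpha$ runs over the multiples of $1/(b+1)$ modulo $1.$ We multiply the formula of Lemma \ref{transfer} by $e(-a\alpha)$ and average over $\alpha.$ This selects the class of $a,$ in which the condition $(n,m)=1$ reduces to $(n,b)=1.$ Detecting the class by additive characters once more, we find
\begin{equation}\label{classes}
\vartheta(N;a)=\frac{b}{\varphi(m)}\sum_{\alpha}e(-a\alpha)W(\alpha)+O\big(N^{\lambda}L^{-C}\big),\qquad W(\alpha)=\sum_{\substack{0\le n<N\\(n,b)=1}}t(n)e(n\alpha).
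\end{equation}
Separating the last digit of $n$ and using $b\alpha\equiv-\alpha\pmod1$ gives
\[W(\alpha)=T_M(-\alpha)\sum_{\substack{0<j<b\\(j,b)=1}}(-1)^je(j\alpha)+O(1).\]
By Lemma \ref{sup}, all terms of \eqref{classes} with $\alpha\not\equiv\pm\theta_0$ can be absorbed into the error. The other two terms are complex conjugates. The symmetry $j\mapsto b-j$ shows that
\[\sum_{\substack{0<j<b\\(j,b)=1}}e^{i\gamma j}=\kappa e^{i(\pi-\gamma)/2},\qquad\text{where}\quad\kappa=\sum_{\substack{0<j<b\\(j,b)=1}}\cos\Big(\gamma\Big(j-\frac b2\Big)\Big).\]
Each cosine is positive, so $\kappa>0.$ Writing $\psi=\Arg Z(M),$ we arrive at
\begin{equation}\label{formula}
\vartheta(N;a)=\frac{2b\kappa}{\varphi(m)}|Z(M)|\re\Big(e(a\theta_0)\,e^{i(\frac{\pi}{2}-\frac{\gamma}{2}-\psi)}\Big)+O\big(N^{\lambda}L^{-C}\big).
\end{equation}
In particular, $\vartheta(N;a)\ll N^{\lambda}.$

The sum of $e(a\theta_0)$ over the reduced classes $a$ modulo $b+1$ equals $\mu(b+1),$ and the primes dividing $b+1$ contribute $O(1)$ to $\vartheta(N).$ Therefore
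\begin{equation}\label{total}
\vartheta(N)=\mu(b+1)\frac{2b\kappa}{\varphi(m)}|Z(M)|\sin\Big(\psi+\frac{\gamma}{2}\Big)+O\big(N^{\lambda}L^{-C}\big).
\end{equation}
By Lemma \ref{sector} we have $|Z(M)|\asymp N^{\lambda}$ and $0\le\psi\le\frac{\pi}{2}-\gamma,$ so the sine is at least $\sin(\gamma/2)>0.$ If $b+1$ is squarefree, this gives $\mu(b+1)\vartheta(N)\asymp N^{\lambda}.$ If it is not, the main term vanishes. Parts (i) and (ii) now follow from \eqref{partial}.

For part (iii) we use $e(\pm\theta_0)=-e^{\mp i\gamma}.$ The real part in \eqref{formula} equals
\[-\sin\Big(\psi+\frac{3\gamma}{2}\Big)\quad\text{if }a=1,\qquad-\sin\Big(\psi-\frac{\gamma}{2}\Big)\quad\text{if }a=-1.\]
The first expression is negative and bounded away from $0$ for $0\le\psi\le\omega.$ The second is positive at $\psi=0$ and negative at $\psi=\omega.$ By Lemma \ref{sector}, $\psi$ alternates between these two values as $N$ runs through the powers of $b.$ Partial summation completes the proof.
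\end{proof}

\begin{proof}[Proof of Theorem \ref{Sqfree}]
Now $b=2$ and $\theta_0=\frac13,$ and we have $\lambda>\frac34.$ We may assume that $x=N$ is a large integer. For odd $q$ let
\[U_q(N)=\sum_{0\le n<N,\ q\mid n}t(n)=\frac1q\sum_{h\bmod q}T_N\Big(\frac hq\Big).\]
Doubling permutes the fractions $h/q$ modulo $1,$ so the only ones excluded in the second part of Lemma \ref{sup} are $\pm\frac13.$ Thus
\begin{equation}\label{smallq}
U_q(N)=\mathbf 1_{3\mid q}\,\frac2q\re Z(N)+O\big(N^{\lambda-c_0/\log(2q)}\big).
\end{equation}

For larger $q$ we argue differently. Choose $u$ with $2^u\le q<2^{u+1}$ and put $M=\lfloor N/4^u\rfloor.$ Then $U_q(N)=U_q(4^uM)+O(q),$ and \eqref{product} gives $T_{4^uM}(\theta)=P_u(\theta)P_u(2^u\theta)T_M(4^u\theta).$ By orthogonality, each of the first two factors has mean square $2^u$ over the points $h/q.$ The Cauchy--Schwarz inequality and Lemma \ref{sup} yield
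\begin{equation}\label{largeq}
U_q(N)\ll2^uM^{\lambda}+q\ll N^{\lambda}q^{1-2\lambda}+q.
\end{equation}

Since $t(4n)=t(n),$ we have
\[\sum_{1\le n<N}\mu^2(n)t(n)=\sum_{d\text{ odd}}\mu(d)\big(U_{d^2}(N)-U_{d^2}(\lceil N/4\rceil)\big).\]
The difference on the right is the sum of $t(n)$ over $0<n<N$ with $d^2\mid n$ and $4\nmid n,$ so its absolute value is at most $N/d^2.$ Hence the terms with $d>N^{1/4}$ contribute $O(N^{3/4}).$ Let $Y=\exp(\varepsilon\sqrt{\log N}),$ with a small fixed $\varepsilon>0.$ By \eqref{largeq}, the terms with $Y<d\le N^{1/4}$ contribute $O(N^{\lambda}Y^{3-4\lambda}+N^{3/4}).$

For $d\le Y$ we insert \eqref{smallq}. If $\varepsilon$ is small enough, the errors add up to $O(N^{\lambda}/Y).$ In the main terms we use $Z(N)=3Z(\lceil N/4\rceil)+O(1),$ which follows from \eqref{product} and $Z(4)=3,$ together with
\[\sum_{\substack{d\le Y\text{ odd}\\3\mid d}}\frac{\mu(d)}{d^2}=-\frac19\prod_{p\ge5}\Big(1-\frac1{p^2}\Big)+O\Big(\frac1Y\Big)=-\frac1{\pi^2}+O\Big(\frac1Y\Big).\]
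Altogether, for some $c>0,$
\[\sum_{1\le n<N}\mu^2(n)t(n)=-\frac{4}{3\pi^2}\re Z(N)+O\Big(N^{\lambda}e^{-c\sqrt{\log N}}\Big).\]
As $T_N(0)=O(1),$ we have $U_3(N)=\frac23\re Z(N)+O(1),$ and the stated formula follows. Finally, $\re Z(N)\asymp N^{\lambda}$ by Lemma \ref{sector}, since here $\omega=\pi/6.$
\end{proof}

\begin{Rem}
The proof of Theorem \ref{Main} gives an asymptotic formula for the lead. If $b\ge2^{16}$ is even and $b+1$ is squarefree, then by \eqref{partial} and \eqref{total}
\[\pi_b(0,x)-\pi_b(1,x)\sim\frac{2b\,\mu(b+1)}{\varphi(b)\varphi(b+1)\log x}\sum_{\substack{n\le x\\(n,b)=1}}(-1)^{s_b(n)}\cos\frac{\pi bn}{b+1}.\]
Because \eqref{SW} rests on Siegel's theorem, our argument gives no value of $x$ from which the inequalities hold.
\end{Rem}

\begin{Rem}
For $b=2^k,$ the parity of $s_b(p)$ is that of the number of ones in the binary places $0,k,2k,\dots$ of $p.$ Conjecture \ref{ConjS} is the case $k=1$ of this family of races. Theorem \ref{Main} decides all the cases $k\ge16$ in which $2^k+1$ is squarefree.
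\end{Rem}

\begin{Rem}
In part (i) of Theorem \ref{Main}, the size of $b$ matters only for Lemma \ref{transfer}. A proof of that lemma for $b=2$ would therefore give part (ii) of Conjecture \ref{ConjS}, and part (i) for large $x.$ Our treatment of the minor arcs cannot supply it, since $\lambda_2=0.792\ldots$ is smaller even than the exponent $\frac45$ in \eqref{Vin}. We also leave open whether $E_b(x)$ changes sign infinitely often when $b+1$ is not squarefree.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{AS} J.-P. Allouche and G. Skordev, Von Koch and Thue--Morse revisited, \textit{Fractals} \textbf{15} (2007), 405--409.
\bibitem{Coquet} J. Coquet, A summation formula related to the binary digits, \textit{Invent. Math.} \textbf{73} (1983), 107--115.
\bibitem{DSk} M. Drmota and M. Ska{\l}ba, Rarified sums of the Thue--Morse sequence, \textit{Trans. Amer. Math. Soc.} \textbf{352} (2000), 609--642.
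\bibitem{DSt} M. Drmota and T. Stoll, Newman's phenomenon for generalized Thue--Morse sequences, \textit{Discrete Math.} \textbf{308} (2008), 1191--1208.
\bibitem{FM} \'E. Fouvry and C. Mauduit, Sommes des chiffres et nombres presque premiers, \textit{Math. Ann.} \textbf{305} (1996), 571--599.
\bibitem{Gallagher} P. X. Gallagher, The large sieve, \textit{Mathematika} \textbf{14} (1967), 14--20.
\bibitem{Gelfond} A. O. Gelfond, Sur les nombres qui ont des propri\'et\'es additives et multiplicatives donn\'ees, \textit{Acta Arith.} \textbf{13} (1968), 259--265.
\bibitem{Littlewood} J. E. Littlewood, Sur la distribution des nombres premiers, \textit{C. R. Acad. Sci. Paris} \textbf{158} (1914), 1869--1872.
\bibitem{MR} C. Mauduit and J. Rivat, Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers, \textit{Ann. of Math. (2)} \textbf{171} (2010), 1591--1646.
\bibitem{Maynard} J. Maynard, Primes and polynomials with restricted digits, \textit{Int. Math. Res. Not. IMRN} (2022), no. 14, 10626--10648.
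\bibitem{Newman} D. J. Newman, On the number of binary digits in a multiple of three, \textit{Proc. Amer. Math. Soc.} \textbf{21} (1969), 719--721.
\bibitem{Sh1} V. Shevelev, A conjecture on primes and a step towards justification, preprint (2007), arXiv:0706.0786.
\bibitem{Sh2} V. Shevelev, Generalized Newman phenomena and digit conjectures on primes, \textit{Int. J. Math. Math. Sci.} (2008), Art. ID 908045.
\bibitem{SM} V. Shevelev and P. J. C. Moses, Tangent power sums and their applications, \textit{Integers} \textbf{14} (2014), Paper A64.
\bibitem{Vaughan} R. C. Vaughan, \textit{The Hardy--Littlewood method}, Second edition, Cambridge Tracts in Mathematics 125. Cambridge University Press, Cambridge, 1997.
\bibitem{Zygmund} A. Zygmund, \textit{Trigonometric series}, Vol. II, Second edition. Cambridge University Press, Cambridge, 1959.

\end{thebibliography}
\end{document}
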